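\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vw}{\vc{w}}
\newcommand{\vz}{\vc{z}}
\newcommand{\vU}{\vc{U}}
\newcommand{\vV}{\vc{V}}
\newcommand{\vA}{\vc{A}}
\newcommand{\vF}{\vc{F}}
\newcommand{\vf}{\vc{f}}
\newcommand{\tr}{\widetilde r}
\newcommand{\tU}{\widetilde{\vU}}
\newcommand{\tf}{\widetilde{\vf}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\LL}{\mathbb{L}}
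\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\ddt}{\frac{{\rm d}}{{\rm d}t}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{\bf Global approximate controllability\\ for the barotropic Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the barotropic Navier--Stokes system in a bounded three--dimensional domain with no--slip boundary, driven by a force supported in an arbitrarily small open set. We show that any smooth initial state with positive density can be steered, in any prescribed time, arbitrarily close to any finite energy state of the same total mass. No smallness is required, and the controlled solution is strong and free of vacuum.
\end{abstract}

\section{Introduction}

J.-L.~Lions \cite{JLL} asked whether a viscous fluid can be brought close to an arbitrary state by acting only on a small part of its container. For incompressible fluids, global results were obtained by Coron \cite{Cor} and by Coron, Marbach, and Sueur \cite{CMS} under the Navier slip condition, and by Fursikov and Imanuvilov \cite{FI} in the absence of uncontrolled walls. Coron et al.\ \cite{CMSZ} treated no--slip walls of a rectangle with the help of a small distributed force.

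Much less is known for compressible fluids. Ervedoza et al.\ \cite{EGGP} proved local exact controllability of the 1D system near a constant state with non--zero velocity, see also Ervedoza and Savel \cite{ES}. Ervedoza, Glass, and Guerrero \cite{EGG} extended this to dimensions two and three, with the control acting on the whole boundary. Local results for heat conducting and for electrically conducting fluids are due to Molina \cite{Mol} and Tao \cite{Tao}. In this approach the initial state must be close to the target, and the target flow must have enough time to flush the domain. Without the latter condition, null controllability fails for the linearized system, see Maity \cite{Mai}. Nersisyan \cite{Ner} controlled large solutions of the inviscid system, but with forces spread over the whole torus. Koike, Sueur, and Vergara-Hermosilla \cite[Section 1.3]{KSV} observe that all controllability results for the compressible Navier--Stokes system are local, and they propose the global problem.

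We solve the problem of global approximate controllability for the 3D barotropic system. The result has the following features:
\begin{itemize}
\item The control is a smooth force in the momentum equation, supported in an arbitrary open set $\omega$. The fluid adheres to the whole boundary.
\item The control time is arbitrary, and so is the size of the initial and the target state. The only relation between the two states is the equality of their masses.
\item The controlled solution is strong, although no global regularity theorem is available for large data.
\end{itemize}

The method comes from Feireisl's work on data assimilation \cite{Fei}. There, \emph{conditional regularity} turns a pointwise bound on a solution into bounds on its derivatives. The \emph{relative energy} then shows that a forcing built from finitely many samples synchronizes a second solution with the first one. In \cite{Fei} the pointwise bound is a hypothesis, and the forcing acts everywhere and in both equations. Here we apply both tools to the controlled solution. Interpolating between the two resulting estimates allows us to recover the pointwise bound, so it does not have to be assumed.

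To localize the force, we use the fact that in a vacuum region the momentum equation reduces to the elliptic Lam\'e system. By Runge approximation, any force acting in a \emph{connected} vacuum region that meets $\omega$ can be imitated from $\omega$. We therefore open a cavity in $\omega$, draw from it a cloud of tiny bubbles, spread them over the domain, and place in each bubble a sample of the distributed force we wish to apply. As long as the solution is strong, its flow is a homeomorphism, so the bubbles remain attached to the cavity by thin threads of vacuum. At the very end, the vacuum is replaced by a small positive density.

Several other ingredients are borrowed. Passing through a distant state with better control properties is in the spirit of Coron's return method \cite{Cor}. Runge approximation was used in Lagrangian control of Stokes flows by Glass and Horsin \cite{GH}. The estimate of the material derivative goes back to Hoff \cite{Hof}, and we use it in the form given by Sun, Wang, and Zhang \cite{SWZ}. The density bound rests on the effective viscous flux, see \cite{Hof} and P.-L.~Lions \cite{PLL}, and on an estimate with a decreasing H\"older exponent of the kind introduced by Bahouri and Chemin \cite{BC}.

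Section \ref{M} contains the statement of the result. Section \ref{P} deals with conditional regularity, the relative energy, and stability. In Section \ref{R}, we construct a reference solution driven by a distributed force. The main work is done in Section \ref{S}, where this force is replaced by one acting in the vacuum. In Section \ref{C}, we move the force to $\omega$ and finish the proof.

\section{Problem formulation and the main result}
\label{M}

Let $\Omega \subset R^3$ be a bounded connected open set of class $C^\infty$. The density $\vr$ and the velocity $\vu$ satisfy
\begin{equation} \label{NS}
\begin{aligned}
\partial_t \vr + \Div (\vr \vu) &= 0, \\
\partial_t (\vr \vu) + \Div (\vr \vu \otimes \vu) + \Grad p(\vr) &= \LL \vu + \vF, \qquad \vu|_{\partial \Omega} = 0,
\end{aligned}
\end{equation}
where
\[
p(\vr) = \vr^\gamma,\ \gamma > 1, \qquad \LL \vu = \mu \Delta_x \vu + \Big( \frac{\mu}{3} + \lambda \Big) \Grad \Div \vu, \quad \mu > 0,\ \lambda \geq 0 .
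\]
We set $\nu = \frac43 \mu + \lambda$. The norm of $L^q(\Omega)$ is denoted by $\| \cdot \|_q$, and $L^pX$ stands for $L^p(I;X)$ on the time interval $I \subset [0,T]$ under consideration. We use two transport operators, acting componentwise on vectors:
\[
D_t h = \partial_t h + \vu \cdot \Grad h, \qquad \DD h = \partial_t h + \Div (h \vu).
\]

\subsection{Strong solutions}

The intermediate steps of the proof involve vacuum. We work with forces in the space $\mathcal F$ with the norm
\[
\| \vF \|_{\mathcal F} = \| \vF \|_{C(I;L^2)} + \| \vF \|_{L^2L^6} + \| \partial_t \vF \|_{L^2W^{-1,2}} .
\]

\begin{Definition}[\bf Strong solution]
Let $\vF \in \mathcal F$. A pair $(\vr, \vu)$, $\vr \geq 0$, is a \emph{strong solution} on a compact interval $I$ if it satisfies \eqref{NS} a.e.\ and
\[
\| (\vr, \vu) \|_{\mathcal X} = \| \vr \|_{L^\infty W^{1,6}} + \| \vu \|_{L^\infty W^{2,2}} + \| \vu \|_{L^2W^{2,6}} + \| \partial_t \vu \|_{L^2W^{1,2}} + \| \sqrt{\vr} D_t \vu \|_{L^\infty L^2} < \infty .
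\]
\end{Definition}

This quantity controls a H\"older norm of $(\vr, \vu)$ in $I \times \Ov\Omega$ and the norm of $\Grad \vu$ in $L^4L^\infty$. The flow of $\vu$ consists of $C^1$ diffeomorphisms of $\Ov\Omega$. Along each trajectory, either $\vr$ vanishes identically, or it is positive and $D_t \log \vr = - \Div \vu$.

Data $(\vr_0, \vu_0, \vF)$ with initial time $s$ are called \emph{admissible} if $\vr_0 \geq 0$, $\vu_0|_{\partial \Omega} = 0$,
\begin{gather*}
\LL \vu_0 - \Grad p(\vr_0) + \vF(s) = \sqrt{\vr_0}\, \vc h, \\
\| {\rm data} \| = \| \vr_0 \|_{W^{1,6}} + \| \vu_0 \|_{W^{2,2}} + \| \vc h \|_2 + \| \vF \|_{\mathcal F} < \infty .
\end{gather*}
Passing to weak limits in the momentum equation, we see that every time slice of a strong solution is admissible, with $\| \vc h \|_2 \leq \| (\vr, \vu) \|_{\mathcal X}$.

\subsection{Main result}

We compare states in the energy distance
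\[
\mathfrak d \big[ (\vr, \vu), (r, \vU) \big] = \| \vr - r \|_\gamma + \| \sqrt{\vr} \vu - \sqrt{r} \vU \|_2 .
\]

\begin{Theorem}[\bf Small--time global approximate controllability] \label{T}
Let $\omega \subset \Omega$ be a non--empty open set, and let $T > 0$, $\ep > 0$. Suppose
\[
\vr_0 \in C^\infty(\Ov\Omega),\ \ \min_{\Ov\Omega} \vr_0 > 0, \qquad \vu_0 \in C^\infty(\Ov\Omega; R^3),\ \ \vu_0|_{\partial \Omega} = 0,
\]
\[
0 \leq \vr_1 \in L^\gamma(\Omega), \qquad \sqrt{\vr_1} \vu_1 \in L^2(\Omega; R^3), \qquad \int_\Omega \vr_1 \dx = \int_\Omega \vr_0 \dx .
\]

Then there is $\vF \in C^\infty_c([0,T] \times \omega; R^3)$ such that \eqref{NS} has a strong solution $(\vr, \vu)$ on $[0,T]$ with initial state $(\vr_0, \vu_0)$, satisfying $\vr > 0$ in $[0,T] \times \Ov\Omega$ and
\begin{equation} \label{goal}
\mathfrak d \big[ (\vr, \vu)(T), (\vr_1, \vu_1) \big] < \ep .
\end{equation}
\end{Theorem}

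The same control works for finite energy weak solutions, understood as in \cite{FJN}.

\begin{Corollary}[\bf Weak solutions] \label{Cw}
Let $\gamma > \frac32$, and put $\vc g = \vF / \vr$, with $\vF$ and $\vr$ as in Theorem \ref{T}. There is $\delta > 0$ such that \eqref{goal} holds for every finite energy weak solution that is driven by the force $\vc g$ per unit mass and starts at $\mathfrak d$--distance less than $\delta$ from $(\vr_0, \vu_0)$.
\end{Corollary}

\begin{Remark}
For $\gamma > \frac32$, global finite energy weak solutions of the unforced system tend in the distance $\mathfrak d$ to the constant state at rest, see Feireisl and Petzeltov\'a \cite{FP}. We may apply Corollary \ref{Cw} with this state as $(\vr_0, \vu_0)$. Thus smoothness and positivity of the initial data can be dropped if we allow a waiting period, whose length depends on the solution.
\end{Remark}

\begin{Remark}
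The proof uses that the viscosity coefficients do not degenerate as $\vr \to 0$. It gives no bound on the size of $\vF$.
\end{Remark}

In what follows, $\Gamma \geq 1$ denotes various non--decreasing functions depending only on $\Omega$, $T$, $\mu$, $\lambda$, $\gamma$.

\section{Preliminary results concerning the forced system}
\label{P}

\subsection{The Lam\'e operator}

Let $\LL^{-1}$ be the solution operator of the homogeneous Dirichlet problem. For $1 < q < \infty$, it maps $W^{-1,q}$ to $W^{1,q}_0$ and $L^q$ to $W^{2,q}$ boundedly. Moreover,
\begin{equation} \label{log}
\| \Grad \LL^{-1} \Grad \pi \|_\infty \leq C \Big( 1 + \| \pi \|_\infty \log \big( e + \| \Grad \pi \|_6 \big) \Big),
\end{equation}
see \cite[Section 2]{SWZ}. By Solonnikov \cite{Sol}, the Green matrix satisfies
\begin{equation} \label{Green}
| \nabla_x^j \nabla_y^k \mathbb G(x,y) | \leq C |x - y|^{-1-j-k}, \quad j + k \leq 2 .
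\end{equation}
Put $\Theta = e \, {\rm diam}[\Omega]$ and
\[
[\vw]_{LL} = \sup_{x \ne x'} \frac{|\vw(x) - \vw(x')|}{|x - x'| \log (\Theta / |x - x'|)} .
\]
Splitting the Green representation into the regions $|y - x| \leq C|x - x'|$ and $|y - x| > C|x - x'|$, we get from \eqref{Green}
\begin{align}
[\LL^{-1} \Grad \pi]_{LL} &\leq C \| \pi \|_\infty, \label{LL} \\
\| \LL^{-1} \vc h \|_{C^{1,1/2}(\Ov\Omega)} &\leq C \sup_{x,R} R^{-5/2} \int_{B(x,R) \cap \Omega} |\vc h| \, {\rm d}y . \label{Mor}
\end{align}

Since $\Div \LL = \nu \Delta_x \Div$, the function
\[
\mathcal R \pi = \nu\, \Div \LL^{-1} \Grad \pi - \pi
\]
is harmonic, and $\| \mathcal R \pi \|_2 \leq C \| \pi \|_2$. Let $\Sigma_\delta = \{ x \in \Ov\Omega : {\rm dist}[x, \partial \Omega] < \delta \}$. We use the Schauder estimates for systems in divergence form (\cite[Chapter 5]{GM}) near the boundary, and the interior estimates for harmonic functions elsewhere. This gives
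\begin{equation} \label{Sch}
\| \mathcal R \pi \|_{C^\kappa(\Ov\Omega)} \leq C(\delta) \big( \| \pi \|_{C^\kappa(\Sigma_\delta)} + \| \pi \|_2 \big),
\end{equation}
uniformly for $\kappa$ in compact subsets of $(0,1)$.

\subsection{Conditional regularity}

We need a version of Hoff's estimate that tolerates rough forces and a concentrated component $\vA$ of the velocity.

\begin{Lemma} \label{Hoff}
For every $M \geq 1$ there is $\ep_M \in (0,1)$ with the following property. Let $(\vr, \vu)$ be a strong solution on $I = [s,s']$ driven by $\vF = \vc G - \LL \vA$, where $\vA$ is smooth and vanishes on $\partial \Omega$. Put
\[
\vv = \vu - \vA, \qquad Y(t) = \int_\Omega \vr |D_t \vv|^2 \dx, \qquad Y_0 = \mathop{\rm ess\,liminf}_{t \to s+} Y(t) .
\]
Suppose that $\vr, |\vv|, |\vA|, Y_0 \leq M$, and
\begin{gather*}
\| \nabla_{t,x} \vA \|_{L^\infty L^{12/5}} \leq \ep_M, \qquad \| \nabla^2_{t,x} \vA \|_{L^2L^{6/5}} + \| \vc G \|_{L^\infty W^{-1,6}} + \| \vc G \|_{L^2W^{-1,12}} \leq M, \\
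\| \DD \vc G \|_{W^{-1,2}} \leq \chi(t) + M \| \Grad \vv \|_4, \qquad \| \chi \|_{L^2(I)} \leq M .
\end{gather*}
Then
\[
\| Y \|_{L^\infty(I)} + \| D_t \vv \|_{L^2W^{1,2}} + \| \vv \|_{L^\infty W^{1,6}} \leq \Gamma(M).
\]
\end{Lemma}

\begin{proof}
The constants may depend on $M$. We write $\vv = \vv_1 + \vv_2$, where $\vv_1 = \LL^{-1}(\Grad p(\vr) - \vc G)$ and $\vv_2 = \LL^{-1}(\vr D_t \vu)$. The field $\vv_1$ is bounded in $W^{1,6}$, so $\vv_2$ is bounded in $L^\infty$. Also, $\| \vv_2 \|_{W^{2,2}} \leq C(1 + \sqrt Y)$. The inequality $\| \Grad \vv_2 \|_4^2 \leq C \| \vv_2 \|_\infty \| \vv_2 \|_{W^{2,2}}$ and the embedding $W^{2,12/5} \hookrightarrow W^{1,12}$ yield
\begin{equation} \label{H1}
\begin{aligned}
\| \Grad \vv \|_4^2 + \| \Grad \vv \|_6 &\leq C(1 + \sqrt Y), \\
\| \Grad \vv \|_{12} &\leq C \big( 1 + \| \Grad D_t \vv \|_2 + \| \vc G \|_{W^{-1,12}} \big).
\end{aligned}
\end{equation}
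Here we used that $D_t \vv$ vanishes on $\partial \Omega$.

We apply $\DD$ to the equation $\vr D_t \vv = \LL \vv - \Grad p(\vr) + \vc G - \vr D_t \vA$, using
\begin{equation} \label{comm}
\DD \partial_j h = \partial_j \DD h - \Div (h \, \partial_j \vu), \qquad \DD h = D_t h + h \, \Div \vu,
\end{equation}
and $\DD p(\vr) = (1 - \gamma) p(\vr) \Div \vu$. The result is
\[
\DD (\vr D_t \vv) - \LL D_t \vv = \Div \mathbb Q + \DD \vc G - \vr D_t^2 \vA, \qquad |\mathbb Q| \leq C |\Grad \vu| \big( 1 + |\Grad \vv| \big).
\]
All terms belong to $L^2W^{-1,2}$, and $D_t \vv \in L^2W^{1,2}_0$. By regularization in time and the equation of continuity, $\langle \DD (\vr D_t \vv), D_t \vv \rangle = \frac12 Y'$. Next,
\begin{align*}
\| \mathbb Q \|_2 &\leq C \big( 1 + \| \Grad \vv \|_4^2 + \ep_M \| \Grad \vv \|_{12} \big), \\
\| D_t^2 \vA \|_{6/5} &\leq C \| \nabla^2_{t,x} \vA \|_{6/5} + \| D_t \vu \|_{12/5} \| \Grad \vA \|_{12/5} \leq C \big( 1 + \| \nabla^2_{t,x} \vA \|_{6/5} + \ep_M \| \Grad D_t \vv \|_2 \big).
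\end{align*}
Testing with $D_t \vv$ and using \eqref{H1}, we obtain
\[
\frac12 Y' + \mu \| \Grad D_t \vv \|_2^2 \leq C \| \Grad D_t \vv \|_2 \Big( \widetilde\chi + \sqrt Y + \ep_M \| \Grad D_t \vv \|_2 \Big), \qquad \| \widetilde\chi \|_{L^2(I)} \leq C .
\]
We choose $\ep_M$ so that $C \ep_M \leq \mu/2$. Gronwall's lemma and \eqref{H1} finish the proof.
\end{proof}

\begin{Proposition}[\bf Conditional regularity] \label{CR}
Let $(\vr, \vu)$ be a strong solution, and define $Y_0$ with $\vA = 0$. If $\vr, |\vu|, Y_0 \leq M$ and $\| \vr(s) \|_{W^{1,6}} + \| \vF \|_{\mathcal F} \leq M$, then $\| (\vr, \vu) \|_{\mathcal X} \leq \Gamma(M)$.
\end{Proposition}

\begin{proof}
Lemma \ref{Hoff} applies with $\vc G = \vF$. Hence $m = 1 + \| D_t \vu \|_6 + \| \vF \|_6$ is bounded in $L^2(I)$. Put $y = e + \| \Grad \vr \|_6$. The momentum equation and \eqref{log} give $\| \vu \|_{W^{2,6}} \leq C(m + y)$ and $\| \Grad \vu \|_\infty \leq C(m + \log y)$. By the equation of continuity,
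\[
y' \leq C \big( \| \Grad \vu \|_\infty y + \| \vu \|_{W^{2,6}} \big) \leq C (m + \log y) y .
\]
Thus $y$ is bounded. The other bounds follow from the momentum equation and from $\partial_t \vu = D_t \vu - \vu \cdot \Grad \vu$.
\end{proof}

\subsection{Relative energy and stability}

Because of the vacuum, we take the potential part of the relative energy to be quadratic.

\begin{Lemma}[\bf Relative energy inequality] \label{RE}
Let $(\vr, \vu)$ and $(r, \vU)$ be strong solutions on $I = [s,s']$ driven by $\vF$ and $\vf$, and let $\vr \leq M$. Then $\mathcal E = \int_\Omega \big( \vr |\vu - \vU|^2 + |\vr - r|^2 \big) \dx$ satisfies
\[
\sup_I \mathcal E + \| \vu - \vU \|^2_{L^2W^{1,2}} \leq \Gamma \big( M + \| (r, \vU) \|_{\mathcal X} \big) \Big( \mathcal E(s) + \| \vF - \vf \|^2_{L^2W^{-1,2}} \Big).
\]
\end{Lemma}

\begin{proof}
For $\vw = \vu - \vU$, we have
\begin{align*}
\vr D_t \vw - \LL \vw &= \vF - \vf - \Grad \big( p(\vr) - p(r) \big) - (\vr - r)(\partial_t \vU + \vU \cdot \Grad \vU) - \vr \vw \cdot \Grad \vU, \\
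\DD (\vr - r) &= - \Div (r \vw).
\end{align*}
We test these equations with $\vw$ and $\vr - r$. In the second one, we write $\Div \vu = \Div \vU + \Div \vw$ and use that $\vr - r$ is bounded. This gives
\begin{align*}
\frac12 \mathcal E' + \mu \| \Grad \vw \|_2^2 &\leq C \| \Grad \vU \|_\infty \mathcal E + C \| \vF - \vf \|_{W^{-1,2}} \| \Grad \vw \|_2 \\
&\quad + C \big( 1 + \| \partial_t \vU + \vU \cdot \Grad \vU \|_3 + \| \Grad r \|_3 \big) \sqrt{\mathcal E}\, \| \Grad \vw \|_2 .
\end{align*}
Young's inequality and Gronwall's lemma yield the claim.
\end{proof}

\begin{Proposition}[\bf Local existence and stability] \label{ST}
{\rm (i)} Admissible data generate a unique strong solution on an interval of length at least $1/\Gamma(\| {\rm data} \|)$, or up to the final time if this comes first. On this interval, $\| (\vr, \vu) \|_{\mathcal X} \leq \Gamma(\| {\rm data} \|)$.

{\rm (ii)} Let $(r, \vU)$ be a strong solution on $I = [s,s']$ driven by $\vf$. Let $(\vr_{0,n}, \vu_{0,n}, \vF_n)$ be admissible, with $\| {\rm data} \|$ bounded, and suppose
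\[
(\vr_{0,n}, \vu_{0,n}) \to (r, \vU)(s) \ \mbox{in}\ L^2, \qquad \vF_n \to \vf \ \mbox{in}\ L^2W^{-1,2}.
\]
Then the corresponding strong solutions exist on $I$ for large $n$, and converge to $(r, \vU)$ uniformly in $I \times \Ov\Omega$. Their flows and inverse flows converge uniformly as well.
\end{Proposition}

\begin{proof}
(i) Uniqueness follows from Lemma \ref{RE}. Assume first that $\inf \vr_0 > 0$. For a force of the form $\vr \vc g$, with $\vc g \in \mathcal F$ given, Cho, Choe, and Kim \cite{CCK} construct a unique local strong solution, continuous in time with values in $W^{1,6} \times W^{2,2}$. Its life span and its norm are controlled by $\inf \vr_0$ and by the norms of $\vr_0$, $\vu_0$, $\vc g$. We take $\vc g = \vF / \widetilde\vr$, where
\[
\widetilde\vr \geq \tfrac12 \inf \vr_0, \qquad \| \widetilde\vr \|_{L^\infty W^{1,6}} + \| \partial_t \widetilde\vr \|_{L^\infty L^2} \leq R .
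\]
These conditions define a convex set that is compact in the uniform topology, and on which $\vc g$ is bounded in $\mathcal F$. On a short time interval, $\| \vr \|_{W^{1,6}}$ and $\| \vu \|_{W^{1,2}}$ exceed their initial values by at most one, and $\| \partial_t \vr \|_2 \leq C \| \vr \|_{W^{1,6}} \| \vu \|_{W^{1,2}}$. Hence $\widetilde\vr \mapsto \vr$ maps the set into itself if we choose $R$ large and then the interval short. The map is continuous by compactness and uniqueness, so Schauder's theorem gives a solution driven by $\vF$.

For positive density, $Y_0 = \| \vc h \|_2^2$. As long as $\vr$ and $|\vu|$ exceed their initial maxima by at most one, Proposition \ref{CR} bounds the solution by $\Gamma(\| {\rm data} \|)$, and the solution can be continued. By H\"older continuity, this lasts for a time $1/\Gamma(\| {\rm data} \|)$, regardless of $\inf \vr_0$. For general $\vr_0$, we use the data $\big( \vr_0 + \eta, \vu_0, \vF + \Grad (p(\vr_0 + \eta) - p(\vr_0)) \big)$ and let $\eta \to 0+$.

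(ii) The initial states converge uniformly. Consider the maximal interval on which the solution exists and $|\vr_n - r| + |\vu_n - \vU| \leq 1$. Part (i) bounds $Y_0$, so Proposition \ref{CR} gives a uniform bound in $\mathcal X$ on this interval. In particular, the solutions are equicontinuous, and the length of the interval is bounded below. Lemma \ref{RE} gives convergence in $L^2$, and therefore uniform convergence. By (i), the interval is $I$ for large $n$. The flows converge since $\Grad \vU \in L^1L^\infty$.
\end{proof}

\section{The reference solution}
\label{R}

We first reach the target with a distributed force. Fix $x_* \in \omega$. By density, we may assume that $\vr_1$ is smooth and strictly positive in $\Ov\Omega$, and that $\vu_1 \in C^\infty_c(\Omega \setminus \{ x_* \}; R^3)$. We shall use Bogovskii's theorem: on a connected open set, a test function with zero integral is the divergence of a test vector field, see \cite[Section III.3]{Gal}.

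\subsection{Stopping the fluid}

Let $(r^0, \vU^0)$ be the local unforced solution starting from $(\vr_0, \vu_0)$. Put $t_j = j t_1$, $j = 1, \dots, 7$, where $t_1 > 0$ is so small that $t_7 < T$ lies within its life span. Choose a cut--off function $\zeta_0 \in C^\infty_c(\omega)$ equal to one near $x_*$, and set
\[
\tU = \beta_2(t) \Big[ (1 - \zeta_0) \vU^0 + \zeta_0 \beta_1(t) \vu_0 \Big], \quad 0 \leq t \leq t_7 .
\]
Here $\beta_1, \beta_2$ are smooth with values in $[0,1]$, $\beta_1(0) = 1$, $\beta_1 = 0$ for $t \geq t_1$, $\beta_2 = 1$ for $t \leq t_6$, and $\beta_2 = 0$ near $t_7$. Let $\tr > 0$ solve the equation of continuity with velocity $\tU$ and $\tr(0) = \vr_0$. Let $\tf$ be the force for which $(\tr, \tU)$ solves the momentum equation.

Since $r^0 > 0$, the equation for $\vU^0$ shows that $\partial_t \vU^0 \in C([0,t_7];L^2)$ and $\partial_t^2 \vU^0 \in L^2W^{-1,2}$. The density $\tr$ is continuous with values in $W^{1,6}$, and $\partial_t \tr \in L^\infty L^6$. It follows that $\tf \in \mathcal F$.

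The speed $|\tU|$ is bounded independently of $t_1$. Following the trajectories, we obtain two facts for small $t_1$. First, $(\tr, \tU) = (r^0, \vU^0)$ outside a compact subset of $\omega$ for $t \leq t_6$, so $\tf(t)$ is supported in that subset. Second, there is a ball $B$ centred at $x_*$, $\Ov B \subset \omega$, such that
\begin{equation} \label{rest}
\tU = 0 \ \mbox{in}\ B, \ \mbox{and}\ \tr|_B \ \mbox{is smooth and independent of time, for}\ t \geq t_1 .
\end{equation}
We are free to shrink $B$. In particular, we assume $\vu_1 = 0$ in $B$.

\subsection{Rearranging the mass}

We extend $\tU$ to $[t_7, T]$ by Moser's construction \cite{Mos}. Given $\delta > 0$, take a smooth positive function $r_a$ with the same mass as $\vr_0$, such that $|\tr(t_7)/r_a - 1| \leq \delta$. For $\zeta \in C^\infty_c(\Omega \setminus \Ov B)$, $0 \leq \zeta \leq 1$, put
\[
r_b = (1 - \zeta) r_a + c\, \zeta \vr_1, \qquad c = \int_\Omega \zeta r_a \dx \Big/ \int_\Omega \zeta \vr_1 \dx .
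\]
If $B$ is small and $\zeta = 1$ outside a set of small measure, then $\| r_b - \vr_1 \|_\gamma \leq \delta$. Write $r_a - r_b = \Div \vc b$, with $\vc b \in C^\infty_c(\Omega \setminus \Ov B; R^3)$, and set
\[
\tU = \frac{\beta'(t)\, \vc b}{(1 - \beta(t)) r_a + \beta(t) r_b},
\]
where $\beta$ increases smoothly from $0$ to $1$ on a compact subinterval of $(t_7, T)$. This velocity carries $r_a$ to $r_b$. The ratio of two solutions of the equation of continuity is constant along trajectories. Hence $\tr$ ends within a factor $1 \pm \delta$ of $r_b$.

Finally, we switch on the velocity $\vu_1$ smoothly during a short interval ending at $T$. The resulting change of $\tr$ is uniformly small. Property \eqref{rest} now holds up to $T$.

\subsection{The cavity}

Choose a small ball $B_0$ centred at $x_*$ and $\phi \in C^\infty_c(B)$ such that
\[
\int_B \phi \dx = 0, \qquad |\phi| \leq \tr(t_1), \qquad \phi = - \tr(t_1) \ \mbox{in}\ B_0 .
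\]
By \eqref{rest}, the pair $(\tr + \phi, \tU)$ is a strong solution on $[t_2, T]$, driven by $\tf + \Grad \big( p(\tr + \phi) - p(\tr) \big)$. It satisfies \eqref{goal} if $\delta$, $B$, and the final interval are small enough.

Using a cut--off in time, we split this force as $\vf_0 + \widehat\vf$. Here $\vf_0 \in \mathcal F$ is supported in a compact subset of $\omega$, and $\widehat\vf = 0$ for $t \leq (t_5 + t_6)/2$. We multiply $\widehat\vf$ by cut--off functions $\zeta_n \in C^\infty_c(\Omega)$, with $\zeta_n \to 1$ and $|\Grad \zeta_n| \leq C/{\rm dist}[x, \partial \Omega]$, and mollify. The resulting forces converge in $L^2L^2$, and they are bounded in $\mathcal F$ by Hardy's inequality.

Proposition \ref{ST} now provides a strong solution $(r, \vU)$ on $[t_2, T]$, which we call the \emph{reference solution}, with the following properties:
\begin{itemize}
\item It is driven by $\vf_0 + \vf$, where $\vf \in C^\infty_c((t_5, T] \times \Omega; R^3)$.
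\item It equals $(\tr + \phi, \tU)$ on $[t_2, t_5]$, and it satisfies \eqref{goal}.
\item Its trajectory starting from $x_*$ stays in $B$.
\end{itemize}

\section{Sampling the force in the vacuum}
\label{S}

\begin{Proposition}[\bf Synchronization by forces acting in the vacuum] \label{V}
For all small $\ell > 0$, there are a force $\vF_\ell \in \mathcal F$ vanishing for $t \leq t_3$ and a strong solution $(\vr, \vu)$ on $[t_2, T]$, starting from $(r, \vU)(t_2)$ and driven by $\vf_0 + \vF_\ell$, such that:
\begin{itemize}
\item[{\rm (i)}] $\mathfrak d \big[ (\vr, \vu)(T), (r, \vU)(T) \big] \to 0$ as $\ell \to 0$.
\item[{\rm (ii)}] Let $H(t)$ be the image of $B_0$ under the flow of $\vu$. Then $H(t) \cap \omega \ne \emptyset$ for all $t$, and the support of $\vF_\ell$ is a compact subset of
\[
\mathcal O = \{ (t,x) : t_2 \leq t \leq T,\ x \in H(t) \}.
\]
\end{itemize}
\end{Proposition}

The proof occupies this section. It involves two large constants, $\Ov\vr$ and $\Lambda$, which are fixed in this order in Section \ref{dens}. \emph{Constants denoted by $C_0$ are independent of $\ell$, $\Ov\vr$, and $\Lambda$.} Constants denoted by $C$ may depend on $\Ov\vr$ and $\Lambda$, but not on $\ell$. All limits refer to $\ell \to 0$, with $\Ov\vr$ and $\Lambda$ fixed. We set
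\begin{equation} \label{par}
\alpha = e^{-\Lambda}, \quad \theta = \ell^{\alpha/2}, \quad a_0 = \ell^{16}, \quad a_1 = \theta^{1/3} \ell, \quad \tau = \theta^{1/24}, \quad t_4' = t_4 + \tau < t_5 .
\end{equation}

\subsection{Construction of the force}

Let $E = \exp \int_{t_2}^T \| \Grad \vU \|_\infty \dt$. Since $\vU$ vanishes on $\partial \Omega$, any curve in $\Ov\Omega$ with $|x' - \vU(t,x)| \leq \delta$ satisfies, at any two times,
\begin{equation} \label{dist}
{\rm dist}[x(t), \partial \Omega] \leq E \big( {\rm dist}[x(s), \partial \Omega] + T \delta \big).
\end{equation}
We can therefore fix $\delta_0 \in (0,1)$ and a compact set $\mathcal K_0$, $\Ov B \subset \mathcal K_0 \subset \Omega$, containing every such curve with $\delta = \delta_0$ that meets the support of $\vf$.

Let $\mathcal K_1 \subset \Omega$ be a compact neighbourhood of $\mathcal K_0$. As $\Omega$ is connected and $\mathcal K_1$ is covered by finitely many balls, we can join $x_*$ to each $y \in \mathcal K_1$ by a smooth path $\xi_y : [t_3, t_4] \to \Omega$, so that the paths are bounded in $C^2$ and lie in one compact subset of $\Omega$. We take $\xi_{x_*}$ constant. Let $\mathcal K_2 \subset \Omega$ be a compact neighbourhood of this subset, and put
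\[
K = \sup |\vU| + \sup_y \| \xi_y' \|_{L^\infty} + 2 .
\]

Let $y_i$ be the points of $(x_* + \ell \mathbb Z^3) \cap \mathcal K_1$. There are at most $C_0 \ell^{-3}$ of them. Fix a radial function $\psi \in C^\infty_c(B(0, \frac12))$, $\psi \geq 0$, with integral $4\pi$. The field $\vc W = \nabla \Delta^{-1} \psi$ is smooth in $R^3$, $\vc W(0) = 0$, and $\vc W(y) = y/|y|^3$ for $|y| \geq \frac12$. Given centres $x_i(t) \in \mathcal K_2$, a small radius $a(t)$, and a speed $k(t)$, we define
\begin{equation} \label{q}
q = \frac{k}{a} \sum_i \psi \Big( \frac{x - x_i}{a} \Big), \qquad
\vV = \nu \LL^{-1} \Grad q = k \sum_i \Big[ \vc W \Big( \frac{x - x_i}{a} \Big) + a^2 \vc Z(x, x_i) \Big].
\end{equation}
Here $\vc Z(\cdot, y)$ solves $\LL \vc Z = 0$ with boundary values $-(x - y)/|x - y|^3$. It is smooth in $\Ov\Omega \times \mathcal K_2$. The field $\vV$ points out of each ball $B(x_i, a)$ with speed about $k$, and this will keep the gas away. There are three stages.

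\medskip\noindent{\bf Transport, $t_3 \leq t \leq t_4$.} We put $x_i(t) = \xi_{y_i}(t) + e_i$, with $|e_i| \leq \ell/10$ chosen so that
\begin{equation} \label{sep}
|x_i(t) - x_j(t)| \geq \ell^4 \quad \mbox{for}\ i \ne j .
\end{equation}
The shifts can be chosen one by one. Indeed, the forbidden values of $e_i$ lie within distance $\ell^4$ of at most $C_0 \ell^{-3}$ curves of bounded length, so they fill a volume at most $C_0 \ell^5$. We take $a = a_0$ and $k = K \vartheta(t)$. Here $\vartheta \in C^\infty_c(t_3, t_4)$, $0 \leq \vartheta \leq 1$, $|\vartheta^{(j)}| \leq C_0 a_0^{-j}$ for $j = 1,2$, and $\vartheta = 1$ on $[t_3, t_4] \setminus J$, where $J$ consists of two intervals of total length $a_0/(4K)$.

\medskip\noindent{\bf Inflation, $t_4 \leq t \leq t_4'$.} The centres now move with the fluid, $x_i' = \vu(t, x_i)$. The radius $a(t)$ is smooth, non--decreasing from $\frac34 a_0$ to $a_1$, constant near both end points, and
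\[
|(\log a)^{(j)}| \leq C_0 |\log \ell| \, \tau^{-j}, \quad j = 1,2 .
\]
We take $k = a'$. Outside $[t_3, t_4']$, we put $q = 0$.

\medskip\noindent{\bf Sampling, $t \geq t_4'$.} Let $Q_j$ be the cubes of a grid of side $10\ell$ that meet $\mathcal K_0$. Let $x_{i(j)}(t_4')$ be a centre nearest to the midpoint of $Q_j$. Denote by $Q_j(t)$ the image of $Q_j$ under the flow of $\vu$ started at $t_4'$. Let $\sigma_j$ be the probability density carried by this flow,
\[
\DD \sigma_j = 0, \qquad \sigma_j(t_4', x) = \frac{1}{4 \pi a_1^3} \psi \Big( \frac{x - x_{i(j)}(t_4')}{a_1} \Big).
\]
The sampling operator moves the force acting on each material cell into its bubble:
\[
I_\ell[\vf] = \sum_j \vc c_j(t) \sigma_j, \qquad \vc c_j(t) = \int_{Q_j(t)} \vf \dx .
\]
It vanishes for $t \leq t_5$. We define
\[
\vF_\ell = - \nu \Grad q + I_\ell[\vf], \qquad \vA = {\bf 1}_{\{ t \leq t_4 \}} \vV, \qquad \vv = \vu - \vA .
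\]

\subsection{The working hypotheses}

We consider solutions on $[t_2, s]$, $t_3 \leq s \leq T$, that satisfy, at all relevant times up to $s$,
\begin{gather}
\vr \leq \Ov\vr, \qquad |\vv - \vU| \leq \delta_0, \label{B1} \\
\frac34 \leq \frac{\ell + |x(t) - y(t)|}{\ell + |x(t_4) - y(t_4)|} \leq \frac43 \quad \mbox{for all trajectories}\ x, y \ \mbox{and}\ t_4 \leq t \leq t_4', \label{B2} \\
\int_{t_4'}^t \Big( \| \Div \vu \|_\infty^2 + [\vu]_{LL} \Big) \, {\rm d}t' \leq \Lambda \quad \mbox{for}\ t \geq t_4' . \label{B3}
\end{gather}
On $[t_2, t_3]$ the solution is $(r, \vU)$, and \eqref{B1} holds strictly if $\Ov\vr > \sup r$.

During the inflation, particles move by at most $C_0 \tau$, so the centres stay in $\mathcal K_2$. At time $t_4$, the centres are at least $\frac45 \ell$ apart, and each point near $\mathcal K_0$ is within $\ell$ of one of them. By \eqref{B2}, they remain at least $\ell/3$ apart, and the midpoint of $Q_j$ is within $2\ell$ of $x_{i(j)}(t_4')$. Consequently, $\sigma_j(t)$ is supported in $Q_j(t)$. By \eqref{B1} and the choice of $\mathcal K_0$, the sets $Q_j(t)$ cover the support of $\vf(t)$.

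The force depends on the flow, so we explain how the solution is continued beyond a time $s$, within each stage and for fixed $\ell$. In $C([s, s + h] \times \Ov\Omega) \cap L^2(s, s+h; C^1(\Ov\Omega))$, consider the closed convex set of fields $\widetilde\vu$ that vanish on $\partial \Omega$ and satisfy
\[
|\widetilde\vu| \leq \| \vu(s) \|_\infty + 1, \qquad \| \Grad \widetilde\vu \|_{L^2L^\infty} \leq 1 .
\]
Compute $\vF_\ell$ from the flow continued by $\widetilde\vu$. This force is bounded in $\mathcal F$, it depends continuously on $\widetilde\vu$ in $L^2L^2$, and its value at time $s$ is independent of $\widetilde\vu$. For small $h$, Proposition \ref{ST} gives a solution bounded in $\mathcal X$. Its velocity belongs to the same set, because $\Grad \vu$ is bounded in $L^4L^\infty$. The map $\widetilde\vu \mapsto \vu$ is continuous, and it is compact by the Aubin--Lions lemma. Hence it has a fixed point.

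For fixed $\ell$, the bounds \eqref{B1}--\eqref{B3} control $\vF_\ell$ in $\mathcal F$. By Proposition \ref{CR}, the step $h$ is then bounded below. To obtain a solution on $[t_2, T]$, it is therefore enough to show that, for small $\ell$, the bounds \eqref{B1}--\eqref{B3} imply strictly better ones. \emph{From now on we assume \eqref{B1}--\eqref{B3}.} All estimates below are uniform with respect to $s$ and to the solution.

\subsection{Uniform bounds and convergence}

\noindent{\bf Transport.} Put $d_i = a_0 + |x - x_i(t)|$. By \eqref{sep},
\begin{equation} \label{sum}
\sum_i a_0 / d_i \leq 1 + C_0 \ell^{-7} a_0 \leq 2 .
\end{equation}
Formula \eqref{q} gives
\begin{equation} \label{A}
|\vA| \leq C_0 \sum_i \frac{a_0^2}{d_i^2} \leq C_0, \quad
|\nabla_{t,x} \vA| \leq C_0 \sum_i \frac{a_0}{d_i^2}, \quad
|\nabla^2_{t,x} \vA| \leq C_0 \sum_i \Big( \frac{a_0^2}{d_i^4} + \frac{{\bf 1}_J(t)}{d_i^2} \Big).
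\end{equation}
In particular, $|\vu| \leq C_0$. Integrating, we get on $[t_3, t_4]$
\begin{equation} \label{A2}
\| \nabla_{t,x} \vA \|_{L^\infty L^{12/5}} + \| \nabla^2_{t,x} \vA \|_{L^2L^{6/5}} + \| q \|_{L^\infty L^2} \leq C_0 \ell^{-3} a_0^{1/4} = C_0 \ell .
\end{equation}

\medskip\noindent{\bf Inflation.} The balls $B_i = B(x_i, a)$ are disjoint, and their total volume is at most $C\theta$. Therefore
\begin{equation} \label{q1}
\| q \|_{12} \leq C |\log \ell| \, \tau^{-1} \theta^{1/12} \to 0 .
\end{equation}
Since $x_i' = \vu(t, x_i)$, we have in $B_i$
\[
|D_t q| \leq C \frac{|\log \ell|^2}{\tau^2} + C \frac{|\log \ell|}{\tau} \, \frac{|\vu - \vu(x_i)|}{a} .
\]
Morrey's inequality gives $\| \vu - \vu(x_i) \|_{L^4(B_i)} \leq C a \| \Grad \vu \|_{L^4(B_i)}$. By \eqref{comm}, and since $\vu = \vv$ at this stage,
\begin{equation} \label{q2}
\begin{aligned}
\| \DD \Grad q \|_{W^{-1,2}} &\leq C \big( \| D_t q \|_2 + \| q \|_4 \| \Grad \vu \|_4 \big) \\
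&\leq C \frac{|\log \ell|^2}{\tau^2} \theta^{1/4} \big( 1 + \| \Grad \vu \|_4 \big) \leq 1 + \| \Grad \vv \|_4 .
\end{aligned}
\end{equation}

\medskip\noindent{\bf Sampling.} By \eqref{B3}, the Jacobian of the flow started at $t_4'$ lies between $1/C$ and $C$. Along two trajectories, the logarithmic derivative of $\log (\Theta / |x - y|)$ is bounded in modulus by $[\vu]_{LL}$. Thus
\[
\ell^3/C \leq |Q_j(t)| \leq C \ell^3, \qquad {\rm diam}[Q_j(t)] \leq C \ell^\alpha = C \theta^2 .
\]
We claim that $\sigma = \ell^3 \sum_j \sigma_j$ satisfies
\begin{equation} \label{sig}
\int_{B(x,R)} \sigma \, {\rm d}y \leq C R^{5/2} \quad \mbox{for all}\ x \ \mbox{and}\ R > 0.
\end{equation}
For $R \leq \theta^2$, this follows from $\sigma \leq C/\theta$. For $R \geq \theta^2$, the cells that meet $B(x,R)$ lie in $B(x, CR)$, so the integral is at most $C \min \{ R^3, 1 \}$.

We have $|\vc c_j| \leq C \ell^3$ and $\vc c_j' = \int_{Q_j(t)} \DD \vf \dx$. Since $\DD I_\ell[\vf] = \sum_j \vc c_j' \sigma_j$, it follows that
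\[
|I_\ell[\vf]| \leq C \sigma, \qquad |\DD I_\ell[\vf]| \leq C \big( 1 + \| \Div \vu \|_\infty \big) \sigma .
\]
Now \eqref{Mor} and \eqref{sig} yield
\begin{equation} \label{I1}
\| \LL^{-1} I_\ell[\vf] \|_{C^{1,1/2}} \leq C, \qquad \| \DD I_\ell[\vf] \|_{W^{-1,2}} \leq C \big( 1 + \| \Div \vu \|_\infty \big).
\end{equation}
The error $I_\ell[\vf] - \vf$ is bounded in $L^1$, is supported in the union of the cells, and has zero integral over each of them. We test it with $\LL^{-1}(I_\ell[\vf] - \vf)$, which is uniformly Lipschitz by \eqref{I1}, and obtain
\begin{equation} \label{I2}
\| I_\ell[\vf] - \vf \|^2_{W^{-1,2}} \leq C \theta^2 \to 0 .
\end{equation}

\medskip\noindent{\bf Convergence.} By \eqref{A}--\eqref{q2}, \eqref{I1}, and \eqref{B3}, Lemma \ref{Hoff} applies with
\[
\vc G = \vf_0 + I_\ell[\vf] - \nu {\bf 1}_{\{ t > t_4 \}} \Grad q
\]
and with $M$ independent of $\ell$. Hence
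\begin{equation} \label{U1}
\| \vv \|_{L^\infty W^{1,6}} + \| D_t \vv \|_{L^2L^6} + \| \partial_t \vv \|_{L^2L^6} \leq C .
\end{equation}
By \eqref{A2}, \eqref{q1}, and \eqref{I2}, we have $\vF_\ell \to \vf$ in $L^2W^{-1,2}$. The relative energy inequality gives
\begin{equation} \label{U2}
\sup_t \| \vr - r \|_2 + \| \vu - \vU \|_{L^2W^{1,2}} \to 0 .
\end{equation}
The fields $\vv$ are equicontinuous by \eqref{U1}, and $\vA \to 0$ in $L^2$. Therefore
\begin{equation} \label{U3}
\sup_{t,x} |\vv - \vU| \to 0 ,
\end{equation}
which improves the second bound in \eqref{B1}.

Let $\pi = p(\vr) - p(r)$. Subtracting the two momentum equations, we find
\begin{equation} \label{dec}
\vu = \vU + \vV + \LL^{-1} \Grad \pi + \vz_1 + \vz_2,
\end{equation}
where
\[
\vz_1 = \LL^{-1} (\vr D_t \vA), \qquad \vz_2 = \LL^{-1} \Big( \vr D_t \vv - r (\partial_t \vU + \vU \cdot \Grad \vU) - I_\ell[\vf] + \vf \Big).
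\]
By \eqref{U1} and \eqref{I1}, $\vz_2$ is bounded in $L^2C^{1,1/2}$. It tends to zero in $L^2W^{1,2}$, because $\vu - \vU$, $\vV$, $\LL^{-1} \Grad \pi$, and $\vz_1$ do. By interpolation,
\begin{equation} \label{z2}
\vz_2 \to 0 \quad \mbox{in}\ L^2C^1(\Ov\Omega).
\end{equation}
The gradient of $\vz_1$ need not be uniformly small. However, \eqref{Green}, \eqref{A}, and \eqref{sum} give a bound that is linear in $\Ov\vr$:
\begin{equation} \label{z1}
|\Grad \vz_1(x)| \leq C_0 \Ov\vr \sum_i \int_{R^3} \frac{a_0 \, {\rm d}y}{|x - y|^2 (a_0 + |y - x_i|)^2} \leq C_0 \Ov\vr \sum_i \frac{a_0}{d_i} \leq C_0 \Ov\vr .
\end{equation}

\subsection{The force acts in the vacuum}

We show that
\begin{equation} \label{vac}
B \big( x_i(t), \tfrac34 a(t) \big) \subset H(t)
\end{equation}
during both the transport and the inflation. Let $x(t)$ be a trajectory that starts outside $B_0$, and put $R = |x(t) - x_i(t)|$.

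We have $H(t_3) = B_0$, so $R(t_3) \geq a_0$. During the transport, whenever $a_0/2 \leq R \leq a_0$, relations \eqref{q} and \eqref{sep} give
\[
R' \geq K \vartheta \frac{a_0^2}{R^2} - |\vv| - |x_i'| - o(1) \geq - K (1 - \vartheta).
\]
The right--hand side has integral at least $-a_0/4$. Thus $R \geq \frac34 a_0$ on $[t_3, t_4]$.

During the inflation, $\vz_1 = 0$. By \eqref{dec} and \eqref{LL}, the function $[\vu - \vV]_{LL}$ is bounded in $L^2(t_4, t_4')$. Consequently,
\[
n(t) = |\log \ell| \Big( [\vu - \vV]_{LL} + \theta^{1/3} \frac{a'}{a} \Big) \quad \mbox{satisfies} \quad \int_{t_4}^{t_4'} n \dt \leq C \Big( |\log \ell| \sqrt\tau + |\log \ell|^2 \theta^{1/3} \Big) \to 0 .
\]
Split each term $a' \vc W((x - x_i)/a)$ in \eqref{q} into a near part and a far part, using a smooth cut--off between the distances $\ell/20$ and $\ell/10$ from $x_i$. The near parts have disjoint supports and are bounded by $C a' \leq C (a'/a) \theta^{1/3} \ell$. The centres are $\ell/3$ apart. Hence the sum of the far parts and of the terms with $\vc Z$ has gradient at most
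\[
C \frac{a'}{a} \sum_i \frac{a^3}{(\ell + |x - x_i|)^3} \leq C \frac{a'}{a} \, \theta \, |\log \ell| .
\]
This has two consequences. First,
\[
|\vu(x) - \vu(y)| \leq C n(t) \big( \ell + |x - y| \big) \quad \mbox{for all}\ x, y \in \Ov\Omega .
\]
The ratio in \eqref{B2} therefore tends to one uniformly, which improves \eqref{B2}. Second, if $a/2 \leq R \leq a$, then $\log (\Theta / R) \leq C |\log \ell|$, and so $R' \geq a' a^2 / R^2 - C n R$. In this range,
\[
\ddt \log \frac{R}{a} \geq \frac{a'}{a} \Big( \frac{a^3}{R^3} - 1 \Big) - C n \geq - C n .
\]
At the start of the inflation, $R \geq \frac34 a_0 = a$. Hence $R \geq (1 - o(1)) a$, and \eqref{vac} is proved.

By \eqref{vac}, the support of $q$ is a compact subset of $\mathcal O$. The same is true of the densities $\sigma_j$, since they are carried by the flow.

\subsection{Bounds on the density}
\label{dens}

By \eqref{dec},
\begin{equation} \label{div}
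\nu \, \Div \vu = \pi + \mathcal R \pi + \nu \, \Div (\vU + \vV + \vz_1 + \vz_2).
\end{equation}
The term $\mathcal R \pi$ is produced by the wall. To estimate it, we show that the density stays H\"older continuous in a boundary layer.

Fix $\delta_2 > 0$ such that $\Sigma_{2\delta_2} \cap \mathcal K_2 = \emptyset$. By \eqref{q}, $\vV \to 0$ in $C^2(\Sigma_{\delta_2})$. By \eqref{A}, $\vr D_t \vA$ tends to zero in $L^1(\Omega)$ and in $L^\infty(\Sigma_{2\delta_2})$. Hence $\vz_1 \to 0$ in $C^{1,1/2}(\Sigma_{\delta_2})$, by \eqref{Green} and \eqref{Mor}. Both limits are uniform in time.

Let $S(t)$ be the image of $\Sigma_{\delta_2/(2E)}$ under the flow of $\vu$ started at $t_2$. Using \eqref{U3} and \eqref{dist}, forward and backward in time, we get
\[
\Sigma_{\delta_1} \subset S(t) \subset \Sigma_{\delta_2}, \qquad \delta_1 = \delta_2/(4E^2).
\]
By \eqref{dec} and \eqref{LL}, there is a function $\chi \geq 1$, bounded in $L^2$ with respect to time, such that for $x, y \in S(t)$
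\[
|\vu(x) - \vu(y)| \leq \chi(t) |x - y| \log \frac{\Theta}{|x - y|}, \qquad \| \Div (\vU + \vV + \vz_1 + \vz_2) \|_{C^{1/2}(S(t))} \leq \chi(t).
\]
Define
\[
\kappa(t) = \frac12 \exp \Big( - \int_{t_2}^t \chi \, {\rm d}t' \Big) \geq \frac1C, \qquad
N(t) = \sup_{x \ne y \in S(t)} \big| \log \vr(t,x) - \log \vr(t,y) \big| \Big( \frac{\Theta}{|x - y|} \Big)^{\kappa(t)} .
\]
The solution is strong, and $\vr(t_2)$ is bounded away from zero outside $B$. Hence $N$ is a bounded function for each $\ell$, and $N(t_2) \leq C$. Since $\vr \leq \Ov\vr$, the pressure is a Lipschitz function of $\log \vr$. Together with \eqref{Sch}, this gives
\[
\| \pi \|_{C^{\kappa(t)}(S(t))} + \| \mathcal R \pi \|_{C^{\kappa(t)}(\Ov\Omega)} \leq C \big( 1 + N(t) \big).
\]
By the choice of $\kappa$, the weight $(\Theta / |x(t) - y(t)|)^{\kappa(t)}$ is non--increasing along any two trajectories in $S$. We integrate $D_t \log \vr = - \Div \vu$ along both of them and use \eqref{div}. This yields
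\[
N(t) \leq N(t_2) + C \int_{t_2}^t (\chi + N) \, {\rm d}t' ,
\]
so $N \leq C$. Thus $\mathcal R \pi$ is bounded in a fixed H\"older space. It tends to zero in $L^2$ by \eqref{U2}, and therefore
\begin{equation} \label{Rpi}
\sup_{t,x} |\mathcal R \pi| \to 0 .
\end{equation}

Now take any trajectory on which $\vr > 0$. It lies outside $H(t)$, so $q = 0$ along it by \eqref{vac}. Then $\Div \vV = o(1)$ there, by \eqref{q}. Combining \eqref{div}, \eqref{z1}, and \eqref{Rpi}, we obtain for small $\ell$
\[
\nu D_t \log \vr \leq - \vr^\gamma + C_0 (1 + \Ov\vr) + \nu \| \Div (\vU + \vz_2) \|_\infty .
\]
By \eqref{z2}, the time integral of the last term is at most $C_0$ for small $\ell$. Integrating over the time intervals on which $\vr^\gamma > C_0 (1 + \Ov\vr)$, we conclude that
\[
\vr \leq C_0 (1 + \Ov\vr)^{1/\gamma} .
\]
Since $\gamma > 1$, we can \emph{fix} $\Ov\vr > \sup r$ so that the right--hand side is at most $\Ov\vr/2$. This improves the first bound in \eqref{B1}.

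For $t \geq t_4'$, we have $\vV = \vz_1 = 0$. By \eqref{dec}, \eqref{LL}, \eqref{div}, and \eqref{Rpi},
\[
\| \Div \vu \|_\infty + [\vu]_{LL} \leq C_0 \big( 1 + \Ov\vr^{\,\gamma} + \| \Grad \vU \|_\infty + \| \Grad \vz_2 \|_\infty \big).
\]
In view of \eqref{z2}, the integral in \eqref{B3} is at most $C_0 (1 + \Ov\vr^{\,2\gamma})$ for small $\ell$. We \emph{fix} $\Lambda$ to be twice this number.

All of \eqref{B1}--\eqref{B3} have now been improved, so the solution exists on $[t_2, T]$. Assertion (i) of Proposition \ref{V} follows from \eqref{B1}, \eqref{U2}, and \eqref{U3}.

It remains to check that $H(t)$ meets $\omega$. This is clear for $t \leq t_3$. On $[t_3, t_4]$, the centre corresponding to $y_i = x_*$ lies in $H(t)$, within $\ell/10$ of $x_*$. After $t_4$, we follow the trajectory of $\vu$ starting from this centre. It stays in $H(t)$. By \eqref{U3}, it converges uniformly to the reference trajectory of $x_*$, which stays in $B$. Proposition \ref{V} is proved.

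\section{Control from the set $\omega$}
\label{C}

We fix $\ell$ so small that the solution given by Proposition \ref{V} satisfies \eqref{goal}.

\subsection{Moving the force through the vacuum}

We use the following form of the classical Runge property, cf.\ Malgrange \cite{Mal}.

\begin{Lemma} \label{Ru}
Let $H \subset \Omega$ be a connected open set that meets $\omega$. Then the fields $\vc g - \LL \vw$, with $\vc g \in C^\infty_c(H \cap \omega; R^3)$ and $\vw \in C^\infty_c(H; R^3)$, are dense in $L^6(H; R^3)$.
\end{Lemma}

\begin{proof}
Suppose that $\boldsymbol\varphi \in L^{6/5}(H; R^3)$ annihilates all these fields. Then $\LL \boldsymbol\varphi = 0$ in $H$, so $\boldsymbol\varphi$ is real analytic. It vanishes in $H \cap \omega$, and hence in $H$.
\end{proof}

The set $\mathcal O$ is relatively open in $[t_2, T] \times \Omega$. Each slice $H(t)$ is connected, being a homeomorphic image of a ball, and it meets $\omega$. Any compact subset of $H(t)$ is therefore contained in a connected open set that meets $\omega$ and has compact closure in $H(t)$.

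By compactness and a partition of unity in time, $\vF_\ell$ is a finite sum of forces compactly supported in cylinders $J_m \times H_m$. Here the $J_m$ are relatively open intervals in $((t_2 + t_3)/2, T]$, the $H_m$ are as in Lemma \ref{Ru}, and
\[
\mathcal C = \bigcup_m \Ov{J_m} \times \Ov{H_m} \quad \mbox{is a compact subset of}\ \mathcal O .
\]
By mollification, each of these forces is a limit in $\mathcal F$ of finite sums of products $\beta(t) \vc h(x)$, with $\beta \in C^\infty_c(J_m)$ and $\vc h \in L^6(H_m; R^3)$. We apply Lemma \ref{Ru} to each $\vc h$. In this way we find smooth fields $\vc g_n$ and $\vw_n$, supported in $\mathcal C$, such that $\vc g_n$ is compactly supported in $\omega$ and
\[
\vc g_n - \LL \vw_n \to \vF_\ell \quad \mbox{in}\ \mathcal F .
\]

Let $(\vr_n, \vu_n)$ be the solution that starts from $(r, \vU)(t_2)$ and is driven by $\vf_0 + \vc g_n - \LL \vw_n$. By Proposition \ref{ST}, it exists on $[t_2, T]$ and satisfies \eqref{goal} for large $n$. The inverse flows converge uniformly, and the limit maps $\mathcal C$ into a compact subset of $B_0$. Hence $\vr_n = 0$ in a neighbourhood of $\mathcal C$ for large $n$.

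For such $n$, subtracting $\vw_n$ from the velocity changes neither the left--hand sides of \eqref{NS} nor $\sqrt{\vr_n} \vu_n$. The size of $\vw_n$ plays no role here. Thus
\[
(\widehat\vr, \widehat\vu) = (\vr_n, \vu_n - \vw_n)
\]
is a strong solution on $[t_2, T]$ satisfying \eqref{goal}. It is driven by $\widehat\vF = \vf_0 + \vc g_n$, which is supported in a compact subset of $\omega$. Near $t_2$, it coincides with $(\tr + \phi, \tU)$.

\subsection{Removing the vacuum}

For $0 < \eta < 1$ and $t \geq t_1$, put $r_\eta = \tr + (1 - \eta) \phi \geq \eta \tr > 0$. At time $t_2$, consider the data
\[
r_\eta(t_2), \qquad \tU(t_2), \qquad \widehat\vF + \Grad \big( p(r_\eta) - p(\tr + \phi) \big).
\]
The added force is independent of time, supported in $B$, and uniformly bounded. It tends to zero in $W^{-1,2}$ as $\eta \to 0$. The left--hand side of the admissibility condition equals $\tr (\partial_t \tU + \tU \cdot \Grad \tU)(t_2)$, which vanishes in $B$. Hence $\| {\rm data} \|$ is bounded uniformly in $\eta$.

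By Proposition \ref{ST}, for small $\eta$ the corresponding solution exists on $[t_2, T]$ and satisfies \eqref{goal}. Its density is positive. By uniqueness, it equals $(r_\eta, \tU)$ near $t_2$. We fix such an $\eta$.

It remains to reach this state from $(\vr_0, \vu_0)$. Write $\phi = \Div \vc b_0$, with $\vc b_0 \in C^\infty_c(B; R^3)$. On $[0, t_2]$, define
\[
\vr = \tr + (1 - \eta) \beta(t) \phi, \qquad \vu = \tU - (1 - \eta) \beta'(t) \frac{\vc b_0}{\vr},
\]
where $\beta$ is smooth and non--decreasing, $\beta = 0$ on $[0, t_1]$, and $\beta = 1$ near $t_2$. Then $\vr > 0$, and the equation of continuity holds by \eqref{rest}. The momentum equation holds with a force that differs from $\tf$ by a smooth field supported in $B$.

The two pieces agree near $t_2$. Together they form a strong solution on $[0,T]$ with positive density, which satisfies \eqref{goal} and is driven by a force in $\mathcal F$ supported in a compact subset of $\omega$. Finally, we mollify this force. Since $\min \vr_0 > 0$, the mollified data are admissible with bounded $\| {\rm data} \|$. A last application of Proposition \ref{ST} proves Theorem \ref{T}.

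\subsection{Weak solutions}

To prove Corollary \ref{Cw}, denote the solution of Theorem \ref{T} by $(r, \vU)$. It is driven by $r \vc g$, where $\vc g$ is continuous. Let $(\vr, \vu)$ be a finite energy weak solution driven by $\vr \vc g$, and consider the relative energy
\[
\mathcal E(t) = \int_\Omega \Big[ \frac12 \vr |\vu - \vU|^2 + \frac{p(\vr) - p'(r)(\vr - r) - p(r)}{\gamma - 1} \Big] \dx .
\]
We use the estimate behind the weak--strong uniqueness theorem of Feireisl, Jin, and Novotn\'y \cite[Section 4]{FJN}. Suppose that $\gamma > \frac32$, that $r$ is bounded above and away from zero, and that $\Grad r, \Grad^2 \vU \in L^2L^q$ for some $q > \max \{ 3, 3/(\gamma - 1) \}$. Then $\mathcal E(t) \leq C \mathcal E(0)$ on $[0,T]$, where $C$ depends only on $(r, \vU)$, $\vc g$, and a bound for the initial energy.

These hypotheses hold with $q = 6$. For fixed $t$, the relative energy tends to zero if and only if the $\mathfrak d$--distance to $(r, \vU)(t)$ does. Since the inequality \eqref{goal} is strict, Corollary \ref{Cw} follows.

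\end{document}
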